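# Gradient trajectories do not oscillate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the finiteness (non-oscillation) conjecture of Moussu and Kurdyka in every dimension: a convergent trajectory of a real analytic gradient field enters and leaves a subanalytic set only finitely many times. In particular, its unit tangent has a limit, which is the Arnold–Thom conjecture. The theorem holds for nonsmooth, constrained and time-dependent gradient flows definable in any polynomially bounded o-minimal structure. For projected gradient flows on irregular sets, it shows that the active constraints change only finitely many times, with no nondegeneracy assumption.

## 1. Introduction

Hauswirth, Bolognani and Dörfler [HBD] construct projected gradient flows on irregular sets and study their convergence to the set of equilibria. They observe that these flows resemble switched systems, whose modes are the sets of active constraints. This raises the question of how a trajectory settles: can it switch forever? Even without constraints, it is a well-known problem whether a convergent gradient trajectory can cross an analytic hypersurface infinitely often.

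### Known results

Bounded gradient trajectories of analytic functions have finite length (Łojasiewicz [Lo]). Kurdyka [Ku] extended this to o-minimal structures. Kurdyka, Mostowski and Parusiński [KMP] proved Thom's gradient conjecture, that the secants at the limit point converge. This was extended to polynomially bounded structures in [KP]. Do, Jentzen and Kuckuck [DJK] recently extended it to C¹ potentials in all o-minimal structures, including trajectories that go to infinity.

The *finiteness conjecture*, also called the non-oscillation or strong gradient conjecture, asks for much more. It says that the times at which a convergent analytic gradient trajectory lies in a given subanalytic set form finitely many intervals ([KMP, §2], [Ku, Conjecture F]). It was known in dimension two [KMP], on isolated surface singularities [GS], and in special cases in dimension three [Sa, FS, Go]. It is listed as open, even for analytic functions, in [DJK, §1.2].

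### New results

Fix a polynomially bounded o-minimal expansion $\mathcal R$ of the real field. Examples are the semialgebraic sets and the globally subanalytic sets. "Definable" refers to $\mathcal R$.

**Definition.** Let $X\subset\mathbb R\times\mathbb R^n$ and $v:X\to\mathbb R$ be definable, and let $I$ be an interval. A locally absolutely continuous curve $x:I\to\mathbb R^n$ with graph in $X$ is a *gradient curve* of $v$ if the following two conditions hold.

- The function $v(t,x(t))$ is continuous.
- There is a finite partition of $X$ into definable C¹ manifolds $S$, on each of which $v$ is C¹, such that for almost every $t$
$$\langle\dot x(t),\xi\rangle=-d(v|_S)(0,\xi)\quad\text{whenever }(0,\xi)\in T_{(t,x(t))}S.\tag{1}$$

Neither boundedness nor uniqueness is assumed.

**Theorem A.** *For every gradient curve $x$ and every definable $\Sigma\subset\mathbb R^{1+n}$, the set $\{t\in I:(t,x(t))\in\Sigma\}$ is a finite union of points and intervals. Moreover, the germs at $+\infty$ of the coordinates of all gradient curves on half-lines lie in one Hardy field, which is closed under all definable functions.*

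**Corollary B.** *Let $x:[0,\infty)\to\mathcal M$ be a nonconstant gradient trajectory of an analytic function on an analytic Riemannian manifold, converging to $x_0$.*

1. *For every subanalytic $\Sigma\subset\mathcal M$, the set $x^{-1}(\Sigma)$ has finitely many components.*
2. *In any analytic chart at $x_0$, the unit tangent $\dot x/|\dot x|$ has finite length near $t=\infty$, and so converges.*
3. *In any such chart, $|x(t)-x_0|$ is eventually strictly decreasing.*

For a closed set $\mathcal X$, a metric $g$ and a function $\Phi$, let $\Pi(y)$ be the set of $g(y)$-nearest points to $-\operatorname{grad}_g\Phi(y)$ in the tangent cone $T_y\mathcal X$. As in [HBD], a *Krasovskii solution* of the projected gradient flow is a locally absolutely continuous curve in $\mathcal X$ with $\dot x\in\overline{\operatorname{co}}\limsup_{y\to x}\Pi(y)$ almost everywhere.

**Corollary C.** *The finiteness conclusion holds for the following curves.*

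1. *Krasovskii solutions for the Euclidean metric, with $\mathcal X$ closed and definable and $\Phi$ definable and C¹.*
2. *Relatively compact Krasovskii solutions on an analytic Riemannian manifold, with $\mathcal X$ closed and subanalytic, $\Phi$ analytic, and $\Sigma$ a subanalytic subset of the manifold.*
3. *Solutions of $\dot x\in-\partial v_t(x)-N_{X_t}(x)$, with the Clarke subdifferential and normal cone. Here $X$ is closed and definable, and $v:\mathbb R^{1+n}\to\mathbb R$ is definable, continuous and locally Lipschitz in $x$.*

*In particular, if the constraints are finitely many definable inequalities (analytic in case 2), the active set changes only finitely many times.*

Some regularity of the metric is necessary. Let $\alpha\in(0,1)$ be rational, let $J$ be the rotation of $\mathbb R^2$ by a right angle, and put $w=|y|^{\alpha-1}Jy$. Near the origin of $\mathbb R^2\times\mathbb R$, take the metric with inverse matrix $\begin{pmatrix}\mathrm{Id}&w\\ w^T&1\end{pmatrix}$. It is semialgebraic and $\alpha$-Hölder. The gradient flow of $\frac12\big(|y|^2/(1-\alpha)+z^2\big)$ is
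$$\dot y=-y/(1-\alpha)-zw,\qquad\dot z=-z.$$
It rotates $y$ at the constant angular speed $|z||y|^{\alpha-1}$.

We make no claim for structures that are not polynomially bounded.

### Method and credit

We take a maximal Hardy field $K$ closed under definable functions and show that $x\in K^n$. Gradient systems are preserved by the changes of frame $x=a(t)+b(t)y$ with $a\in K^n$ and $b\in K^{>0}$. The proof has three parts.

- If $y$ is bounded, it has finite length (§3).
- Unless $x=a$, the distance $|x-a|$ has the size of an element of $K$ (§4).
- Hence, if $x\notin K^n$, every approximation of $x$ from $K^n$ can be improved. From this we construct a proper extension of $K$, a contradiction (§5).

The first part is a finite-length result of the same kind as those in [KMP, KP, DJK], and it uses the valley-line argument of [Ku]. The three-part division comes from valuation theory, as applied to Hardy fields in [ADH1]. Section 5.3 uses Levinson's method of asymptotic integration. The complex Riccati equation in §5.4 is inspired by [ADH2].

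We use standard o-minimal geometry [vdD] freely. The only other result needed for Theorem A is the preparation theorem, stated in Lemma 2.2.

## 2. Tools

The letter $C$ denotes positive real constants. For germs at $+\infty$, or elements of an ordered field containing $\mathbb R$, write $a\preceq b$ if $|a|\le C|b|$ for some $C$, and $a\prec b$ if this holds for every $C$. Write $a\asymp b$ if $a\preceq b\preceq a$, and $a\sim b$ if $a-b\prec b$. *Bounded* means $\preceq1$. *Integrable* means absolutely integrable near $+\infty$. *Late* means sufficiently large.

### 2.1 The field K

An *$\mathcal R$-Hardy field* (cf. [DMM, §5]) is a set of germs at $+\infty$ of C¹ functions that contains $t$ and is closed under differentiation and under composition with definable functions $\mathbb R^k\to\mathbb R$. The definable germs form one. By Zorn's lemma we may fix a maximal one, $K$.

Composing with characteristic functions shows that each $p\in K^k$ is eventually inside or eventually outside each definable set. By definable choice, $K$ is an elementary extension of $\mathcal R$, and a formula holds at $p$ exactly when it holds at $p(t)$ for all late $t$. Thus a $K$-definable object is a family of real definable objects depending on $t$. By cell decomposition, for each $k$, a $K$-definable function of $u\in K^d$ is jointly $C^k$ in $(t,u)$ for late $t$, outside a $K$-definable set of dimension less than $d$.

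Elements of $K$ are eventually monotone. So bounded elements have integrable derivatives, and integrable elements tend to zero. Put $b^\dagger=b'/b$. If $b,c>0$ and $b\prec c$, then $b^\dagger<c^\dagger$.

Call a germ $u(t)\in\mathbb R^d$ *decided* if it is eventually inside or eventually outside each $K$-definable set.

**Lemma 2.1.** *Let $u$ be locally absolutely continuous with $\dot u=F(t,u)$ almost everywhere, where $F$ is $K$-definable. Then $u\in K^d$ in each of these cases:*

*(a) $u$ is decided;*

*(b) $d=1$, and $u$ stays in a $K$-definable open interval on which $F$ is jointly C¹.*

*Proof.* (a) Consider the germs $G(p,u)$ with $G$ definable and $p\in K^k$. The curve $(p,u)$ eventually stays in a cell on which $G$ is C¹. So these germs are continuous, and therefore $u$ is C¹. It follows that they are C¹, with derivatives of the same form. They form an $\mathcal R$-Hardy field containing $K$, hence equal to $K$.

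(b) For $a\in K$ in the interval, $F(t,a)-a'$ has eventually constant sign. By the comparison theorem for scalar equations, so does $u-a$. By o-minimality, $u$ is decided. ∎

### 2.2 Fields of germs

Call a downward directed family $\mathcal U$ of nonempty open $K$-definable subsets of $K^d$ *generic* if every $K$-definable set contains or misses a member of $\mathcal U$. The germs along $\mathcal U$ of $K$-definable functions then form an elementary extension $L$ of $K$, again by definable choice. A formula holds in $L$ exactly when it holds throughout some member of $\mathcal U$. The field $L$ is closed under $\partial_t$ and the $\partial_{u_j}$.

An $L$-definable set is a family of real sets depending on $(t,u)$, and its $L$-points are definable sections of that family. We will prove inequalities at $L$-points by differentiating these sections. An inequality between definable functions that holds at all $L$-points then holds at all real points, for late $t$ and for $u$ in some member of $\mathcal U$. In the same range, a continuous $L$-definable function is jointly continuous in its argument and $(t,u)$ [vdD, Ch. 6, §2].

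We often use the following fact in an elementary extension $L$ of $\mathcal R$.

**Supremum principle.** *If an $L$-definable function takes its values in a proper convex additive subgroup $\mathcal N$ of $L$, then its absolute value is bounded by one element of $\mathcal N$.*

Indeed, the supremum of its absolute value exists in $L$ and is attained up to a factor of 2.

### 2.3 Three lemmas

In the next two lemmas, $L$ is any elementary extension of $\mathcal R$.

**Lemma 2.2.** *For every $L$-definable $g:L\to L$ there are a finite nonempty $Z\subset L$ and a constant $C$ with these properties.*

*(a) On each interval of $L\setminus Z$, we have $g(y)=\lambda|y-y_0|^mU(y)$, where $\lambda\in L$, $y_0\in Z$, $m\in\mathbb R$, the power function is definable, and $\frac12<U<2$.*

*(b) $|g(y_1)|\le C|g(y)|$ whenever $|y_1-y|\le\frac12\operatorname{dist}(y,Z)$.*

*(c) $|\partial_yg(y)|\operatorname{dist}(y,Z)\le C|g(y)|$ for $y\notin Z$.*

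*In a definable family, $Z$ can be chosen definably, with $|Z|$ and $C$ bounded.*

*Proof.* Part (a), with parameters, is the preparation theorem for polynomially bounded structures [DS, Theorem 2.1]. It implies (b). Enlarge $Z$ so that $\partial_yg$ is continuous, monotone and of constant sign on each interval. Then (c) follows from (b) and the mean value theorem, applied on the side of $y$ where $|\partial_yg|$ is larger. ∎

A *profile* is a bounded continuous $L$-definable function $\Psi:L\to L$.

**Lemma 2.3.** *Let $f:Y\to L$ and $z,\omega:Y\to L^n$ be $L$-definable. Suppose $df=-\langle\omega,dz\rangle$ along every definable path in $Y$, apart from finitely many parameter values.*

*(a) There is a finite nonempty $Z\subset L$ with $\operatorname{dist}(f,Z)\le C|z||\omega|$ on $Y$. This is uniform in families, as in Lemma 2.2.*

*(b) If $z$ is bounded, there is a nondecreasing profile $\Psi$ with $\partial_y\Psi(f)\,|\omega|\ge1$ outside finitely many levels of $f$.*

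*Proof.* Let $\gamma(y)$ be a definable path with $f(\gamma(y))=y$. Along it, $1\le|\omega||\partial_yz|$ with finitely many exceptions. Lemma 2.2(c) gives $\operatorname{dist}(y,Z)\le C|z||\omega|$ along the path, for a finite set $Z$.

Put $m(y)=\inf_{f=y}|z||\omega|$. If $m$ vanished on an interval, we could choose a definable family of such paths with $|z||\omega|\le\varepsilon$. A bounded number of intervals of length $C\varepsilon$ would then cover that interval for every $\varepsilon>0$, which is impossible. So $m>0$ outside a finite set. A path with $|z||\omega|\le2m$ now proves (a).

For (b), note that $\inf_{f=y}|\omega|>0$ outside a finite set, by (a). Choose a path on which $|\omega|$ is at most twice this infimum. Let $\Psi$ have derivative $2\sum_j|\partial_yz_j(\gamma(y))|$ on $f(Y)$ and derivative $0$ elsewhere. It is definable and bounded because each $z_j\circ\gamma$ is bounded and piecewise monotone. ∎

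Finally, let $\varphi(t)=G(t,x(t))$, with $G$ $K$-definable and $x$ locally absolutely continuous. Exhaust by compact sets the cells on which the underlying definable function is C¹. This covers the late times by countably many compact sets $T_k$, on each of which $\varphi$ agrees with an absolutely continuous function $\varphi_k$. Put $\dot\varphi=\dot\varphi_k$ almost everywhere on $T_k$. This derivative obeys the usual rules. Two such functions have the same derivative almost everywhere on the set where they agree.

**Lemma 2.4.** *If $\varphi$ is continuous on $[t_1,t_2]$ and $\dot\varphi\le\ell$ almost everywhere, with $\ell\in L^1[t_1,t_2]$, then $\varphi(t_2)-\varphi(t_1)\le\int_{t_1}^{t_2}\ell$.*

*Proof.* Subtracting a primitive of $\ell+\varepsilon$, we may assume $\dot\varphi<0$ almost everywhere. Suppose $\varphi(t_1)<\varphi(t_2)$. For each intermediate value, consider the last time it is taken. That time cannot be a density point of a set $T_k$ at which $\dot\varphi_k<0$. So these times form a null set whose image is an interval. This is impossible, since each $\varphi_k$ maps null sets to null sets. ∎

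We use this lemma whenever we integrate a differential inequality.

## 3. A Lyapunov function

In §§3–5, $x$ is a gradient curve on a half-line $[t_0,\infty)$. We prove that $x\in K^n$.

Condition (1) survives refinement of the partition, so we may assume the strata are C¹ cells. For late $t$, each point of a stratum $S$ carries a unique vector $V$ such that $(1,V)$ is tangent to $S$ and (1) holds with $V$ in place of $\dot x$. Since $(1,\dot x)$ is tangent to the current stratum almost everywhere, $\dot x=V$ almost everywhere. Put $h=dv(1,V)+|V|^2$. Then on each stratum
$$dv=h\,dt-\langle V,dx\rangle.\tag{2}$$
In particular, $\dot v=h-|V|^2$.

For $a\in K^n$ and $b\in K^{>0}$, passing to the *frame* $(a,b)$ means replacing $x,V,v$ by
$$y=\frac{x-a}b,\qquad\frac{V-a'-b'y}{b},\qquad\frac v{b^2}+\frac{\langle a',y\rangle}b+\frac{b^\dagger}2|y|^2.\tag{3}$$
This preserves (2), with a new $h$, and it preserves continuity of the potential along the curve. The data remain $K$-definable. We may also add an element of $K$ to the potential.

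We work in two settings.

**The ball setting.** Put $L=K$ and $Y=\{\gamma\in X(K):|\gamma|\le1\}$. Let $\theta(\gamma)=\gamma$, $\omega=V$, $q=|\omega|$ and $f=v$. For each $\gamma$, let $D_\gamma$ be the derivation $d/dt$ of $K$.

**The neck setting.** Let $A\subset K^{>0}$ be such that $0<b\preceq c\in A$ implies $b\in A$. It may be empty or all of $K^{>0}$. A *neck* is an interval $(c,b)$ with $c\in A\cup\{0\}$ and $b\in(K^{>0}\setminus A)\cup\{\infty\}$. The necks form a generic family. Let $L$ be its field of germs, call the variable $r$, and put $\partial_s=r\partial_r$.

We have $|r-y_0|\succeq r$ for every $y_0\in K$. So Lemma 2.2(c) gives
$$\partial_sg\preceq g\quad(g\in L),\qquad\partial_sg\prec1\quad(g\in L\text{ bounded}).\tag{4}$$
The second statement follows from the first by subtracting the real number infinitely close to $g$.

Let $Y=\{\gamma\in X(L):|\gamma|=r\}$. On $Y$ define $\theta,\sigma,\omega,q,f$ by
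$$\gamma=r\theta,\qquad V=r(\sigma\theta+\omega),\quad\omega\perp\theta,\qquad q=|\omega|,\qquad f=v/r^2.$$
Along the curve, $\sigma$ is the derivative of $s=\log|x|$. Let $D_\gamma$ be the derivation $\partial_t+\sigma(\gamma)\partial_s$ of $L$. Applying (2) to the section $\gamma$ gives
$$\sigma(\gamma)=-(\partial_s+2)[f(\gamma)]-\langle\omega,\partial_s[\theta(\gamma)]\rangle.$$
Hence, by (4),
$$\sigma+(\partial_s+2)c\ \preceq\ |f-c|+q\qquad\text{for every }c\in L.\tag{5}$$
In this setting, statements about the curve refer to late times at which $|x(t)|$ lies in a sufficiently small neck.

**The basic identity.** In both settings $\theta$ is bounded, and $df=-\langle\omega,d\theta\rangle$ along paths in $Y$. Let $W=\Psi(f)$ for a profile $\Psi$. Outside finitely many levels of $f$, the derivative of $W$ along the flow is given by a definable function $\dot W$ on $Y$. Compare $\dot v=h-|V|^2$ with the value of $D_\gamma[v(\gamma)]$ given by (2). The chain rule yields
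$$\dot W(\gamma)=D_\gamma[W(\gamma)]-\partial_y\Psi(f)\,\big(q^2-\langle\omega,D_\gamma[\theta(\gamma)]\rangle\big).\tag{6}$$
On the right, $D_\gamma$ is applied only to bounded elements of $L$.

**Lemma 3.1.** *Let $Y'\subset Y$ be definable, and let $\mathcal N$ be a nonzero proper convex subgroup of $L$. Call an element* negligible at $\gamma$ *if it is the sum of an element of $\mathcal N$ and an element $\prec q(\gamma)$. Suppose $D_\gamma g$ is negligible for all $\gamma\in Y'$ and all bounded $g\in L$.*

*Then there are a profile $\Psi$ and $\mu\in\mathcal N$ such that $W=\Psi(f)$ satisfies $\dot W\le\mu-q$ at almost all late times at which the curve is in $Y'$.*

*Proof.* At first we ignore finitely many levels of $f$. Take $\Psi_0$ from Lemma 2.3(b), and write $W_i=\Psi_i(f)$ throughout.

If $q(\gamma)\notin\mathcal N$, all negligible elements are $\prec q$, and (6) gives $\dot W_0\le-q/2$. Apply the supremum principle to $q$ on the set where this inequality fails. We obtain a positive $\delta\in\mathcal N$ such that $\dot W_0\le-q/2$ wherever $q>\delta$.

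Let $E=f(\{\gamma\in Y':q\le\delta\})$. On $E$ we have $\partial_y\Psi_0\ge1/\delta$, so the total length of $E$ is $\preceq\delta$. Hence there are profiles with
$$\partial_y\Psi_1=(1-\mathbf 1_E)\,\partial_y\Psi_0,\qquad\partial_y\Psi_2=\mathbf 1_E/\delta.$$
Where $f\in E$, formula (6) and Young's inequality give $\delta\dot W_2\le\rho^2-q^2/2$, for some $\rho\in\mathcal N$ depending on $\gamma$. Apply the supremum principle to the square root of the positive part of $\delta\dot W_2+q^2/2$. It shows that one $\rho\in\mathcal N$ works for all $\gamma$. We take $\rho\ge\delta$.

Put $W=W_1+(\delta/\rho)W_2$, and note that $\delta/\rho$ is bounded.

- Where $f\notin E$, the function $W$ is locally $W_0$ plus a bounded element of $L$. So $\dot W\le-q/2$ up to a negligible term.
- Where $f\in E$, we have $\dot W\le\rho-q^2/(2\rho)\le2\rho-q$ up to a negligible term.

In both cases, the positive part of $3\dot W+q$ lies in $\mathcal N$.

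Now consider an ignored level $c\in L$. At almost every time with $f=c$, we have $\dot f=\dot c$, and $\dot W$ is the derivative of the bounded element $\Psi(c)$. On the definable set where $f=c$ and $\dot f=\dot c$, the computation giving (6) shows that $q^2=\langle\omega,D_\gamma[\theta(\gamma)]\rangle$. So $q$ and $D_\gamma[\Psi(c)]$ lie in $\mathcal N$ there.

The supremum principle now proves the lemma for $3W$. ∎

**Lemma 3.2 (one-way strips).** *Let $\alpha<\beta$ in $L$, and let $Y'\subset Y$ be definable. Suppose that at every $\gamma\in Y'$ with $\alpha<f<\beta$, we have $q\succeq\beta-\alpha$ and $D_\gamma g\prec q$ for all bounded $g$. Then*
$$\chi=\min\Big(1,\max\Big(0,\frac{f-\alpha}{\beta-\alpha}\Big)\Big)$$
*satisfies $\dot\chi\le0$ at almost all late times at which the curve is in $Y'$.*

*Proof.* Inside the strip, the term $-q^2/(\beta-\alpha)$ dominates in (6). Elsewhere $\chi\in\{0,1\}$, so $\dot\chi=0$ almost everywhere. ∎

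**Proposition 3.3.** *Let $a\in K^n$ and $b\in K^{>0}$. If $(x-a)/b$ is bounded, then it has finite length and converges.*

*Proof.* Multiply $b$ by a real constant so that, in the frame $(a,b)$, the curve stays in the unit ball. Apply Lemma 3.1 in the ball setting, with $\mathcal N$ the integrable elements of $K$, and integrate. ∎

## 4. Distances have the size of an element of K

**Proposition 4.1.** *For each $a\in K^n$, either $x=a$ eventually, or $|x-a|\asymp b$ for some $b\in K^{>0}$.*

*Proof.* Pass to the frame $(a,1)$, put $r(t)=|x(t)|$, and suppose both alternatives fail. Let $A$ be the set of $c\in K^{>0}$ for which $r(t)/c(t)$ is unbounded. By Proposition 3.3, $r(t)\prec b$ for every other $b\in K^{>0}$. We work in the neck setting for $A$.

**Step 1. If $A$ is empty, then $r(t)>0$ eventually.**

By Lemma 2.2(a), each nonzero element of $L$ has the form $\lambda r^mg_1$ with $\lambda\in K$ and $g_1\asymp1$.

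Let $g\in L$ be bounded. For fixed $t$ it is bounded and monotone near $r=0$. So if $\partial_sg\ne0$, its exponent $m$ is positive. Thus $|\partial_sg|\le r^\eta$ for some rational $\eta>0$. For small $c\in K^{>0}$, the element
$$(\partial_tg)(c)=g(c)'-c^\dagger(\partial_sg)(c)\tag{7}$$
is therefore integrable. Hence $|\partial_tg|\le1$. For arbitrary $g\in L$, the form $\lambda r^mg_1$ now gives $|\partial_tg|\le k|g|$ for some $k\in K$.

Suppose $r(t)$ has arbitrarily late zeros. Then $0\in X(K)$, and we normalize $v(t,0)=0$. There are arbitrarily late intervals $(t_1,t_2)$ on which $r>0$, with $r=v=0$ at both ends. By (2),
$$h(\gamma)=\partial_t[v(\gamma)]+r\langle V,\partial_t[\theta(\gamma)]\rangle.$$
The supremum principle, for the convex hull of $K$ in $L$, gives one $k\in K$ with $|h|\le k(|v|+r|V|)$ on $Y$. So on such an interval
$$\dot v\le C(|v|+r^2)-\tfrac12|V|^2,$$
where $C$ may depend on the interval.

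Lemma 2.3(a) gives a finite $Z$ with $\operatorname{dist}(f,Z)\preceq q$. Choose a positive $\alpha\in K$ with $\alpha\succ1$ that is not $\asymp$ any element of $Z$. On the strip $\alpha<f<2\alpha$ we have $q\succeq\alpha$, and $\sigma\preceq q$ by (5). So Lemma 3.2 applies. On a late interval $(t_1,t_2)$, this leaves two possibilities.

- We have $f\ge2\alpha$ on an initial segment. There $v\ge r^2>0$ and $\dot v\le Cv$. By Gronwall's inequality, this contradicts $v=0$ at $t_1$.
- We have $f<2\alpha$ throughout. Then $\varphi=3\alpha r^2-v$ satisfies $\varphi\ge\alpha r^2>0$ and $|v|\le4\varphi$, so $\dot\varphi\ge-C\varphi$. This contradicts $\varphi=0$ at $t_2$.

This proves Step 1.

Now let $A$ be arbitrary. Call the curve *recurrent* if, for some $c\in A$, we have $r(t)\le c(t)$ at arbitrarily late times. By Step 1, a curve that is not recurrent eventually stays in every neck.

**Step 2. An approximate equation for the radius.**

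A *trap* is a pair $(J,Z)$, where $J\subset L$ is a closed interval, possibly unbounded, and $Z\subset L$ is finite and nonempty, such that:

- for some neck, $f\in J$ at all late times at which $r(t)$ lies in that neck;
- $\operatorname{dist}(f,Z)\preceq q$ on $Y'=f^{-1}(J)$.

Lemma 2.3(a) provides a trap with $J=L$. Choose a trap with $|Z|$ minimal. Fix $c_0\in Z$ and put
$$\Delta=\operatorname{diam}Z,\qquad F=-(\partial_s+2)c_0,\qquad D=\partial_t+F\partial_s.$$
By (5) and the supremum principle, $|\sigma-F|\le C(q+\Delta)$ on $Y'$.

Let $\mathcal N$ be the convex hull of the nonzero group $\{Dg:g\in L\text{ bounded}\}$. We claim that it is proper. For $c\in K^{>0}$ we have $|c^\dagger|\le c+1/c$, because $c$ or $1/c$ is bounded. So (7) gives $|Dg|\le1+r+1/r+|F|$ for all bounded $g$, which proves the claim.

Put $\Delta^*=0$ if $\Delta\in\mathcal N$, and $\Delta^*=\Delta$ otherwise. By (4), for bounded $g$ and $\gamma\in Y'$,
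$$D_\gamma g-Dg\prec q+\Delta.$$
So Lemma 3.1 applies with the group $\mathcal N+\{y:y\preceq\Delta\}$. It gives a bounded $W$ with $\dot W\le\mu-q$. Choose a bounded $g$ with $\mu+\Delta\le Dg+C\Delta^*$. Since $\dot g\ge Dg-(q+\Delta)/2$, we obtain
$$\dot W-\dot g\le C\Delta^*-(q+\Delta)/2.$$
Hence, on every late time interval spent in a suitable fixed neck,
$$\int|\dot s-F|\,dt\le C+C\int\Delta^*\,dt.\tag{8}$$
The constant is independent of the interval.

**Step 3. If $\Delta\notin\mathcal N$, the curve is recurrent and $\Delta(c)$ is integrable for all large $c\in A$.**

Take a largest gap between consecutive points of $Z$. Let $(\alpha,\beta)$ be any strip of width $\asymp\Delta$ in its middle third. At points of $Y'$ in this strip, $q\succeq\Delta$. So Lemma 3.2 applies and gives a function $\chi$.

Suppose the curve is not recurrent. Then $\chi$ is eventually nonincreasing, so eventually $f\ge\beta$ or eventually $f\le\beta$. Keeping only the parts of $J$ and $Z$ on that side of $\beta$ gives a trap with fewer points. This contradicts minimality.

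So the curve is recurrent. For $c\in A$, consider the ball setting in the frame $(0,c)$, with potential
$$f_c=v/c^2+\tfrac12c^\dagger(|y|^2-1).$$
It agrees with $f$ on $|x|=c$. Lemma 2.3(a) gives a set $Z_c\subset K$ for $f_c$. It has at most $N$ points, with $N$ independent of $c$, because the data form a definable family with parameters $c,c'$.

Divide the middle third of the gap into $N+1$ equal blocks, and use the middle third of each block as a strip. Take $c\in A$ large enough to lie in a neck where the preceding statements hold for all these strips. At $r=c$, the interior of some block misses $Z_c$. On the corresponding strip for $f_c$, the speed in the frame $(0,c)$ is $\succeq\Delta(c)$.

If $\Delta(c)$ is not integrable, Lemma 3.2 applies to this strip in the ball setting too. The functions $\chi$ for $|x|\le c$ and for $|x|\ge c$ agree at $|x|=c$. Together they give an eventually nonincreasing function along the whole curve. As before, this produces a trap with fewer points, for a neck with lower end $c$. This contradiction proves Step 3.

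**Step 4. The curve is not recurrent.**

Suppose it is. Take $c\in A$ large, so that $\Delta^*(c)$ is integrable. By o-minimality there is a real $C_1>1$ such that, for every real $C_2>C_1$, the function $F-c^\dagger$ has constant sign on $C_1c\le r\le C_2c$ for late $t$.

The curve crosses this annulus in both directions at arbitrarily late times. In one of the two directions, each crossing has
$$\int|\dot s-F|\,dt\ge\log(C_2/C_1).$$
On the annulus, (4) gives $\Delta^*\le C_2^{\,C}\Delta^*(c)$. So the integral of $\Delta^*$ over a late crossing tends to zero. For large $C_2$, this contradicts (8).

**Step 5. Conclusion.**

The curve eventually stays in every neck, and $\Delta^*=0$ by Step 3. By (8), $e=\dot s-F$ is integrable. On a small neck, $F$ is jointly C¹ and monotone in $r$. Choose a late $T$ with $\int_T^\infty|e|<1$.

If $F$ is nonincreasing, solve $\dot{\tilde s}=F(t,\exp\tilde s)$ forward from $\tilde s(T)=s(T)$. The derivative of $|\tilde s-s|$ is at most $|e|$, so $|\tilde s-s|\le1$ for all $t\ge T$. If $F$ is nondecreasing, solve backward from $\tilde s(T_j)=s(T_j)$, with $T_j\to\infty$, and take a limit. This gives the same bound.

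By Lemma 2.1(b), $\exp\tilde s\in K$. But $r(t)\asymp\exp\tilde s$, contrary to our assumption. ∎

## 5. The curve lies in Kⁿ

Suppose $x\notin K^n$. We derive a contradiction.

### 5.1 The nest of approximations

The *nest* consists of the open balls $B(a,b)\subset K^n$ with $x-a\prec b$. Let $R\subset K^{>0}$ be the set of their radii. It is closed upward and under multiplication by positive reals.

For any $a\in K^n$, Propositions 4.1 and 3.3 give $b_1\in K^{>0}$ such that $(x-a)/b_1$ has a nonzero limit $\ell$. Then $x-a-b_1\ell\prec b_1$, so $b_1\in R$. It follows that each $b\in R$ admits $b_1\in R$ with $b_1\prec b$, that the nest is downward directed, and that no point of $K^n$ lies in all its balls.

Choose a $K$-definable set $M$ of least dimension $d$ that meets every ball of the nest. Then $d\ge1$. Up to a set of lower dimension, $M$ is a finite union of C¹ graphs with bounded slope over open subsets of coordinate $d$-planes. One of these graphs meets every ball, and we replace $M$ by it. Write its points as $m(u)=(u,\phi(u))$, and let $\pi$ be the projection to $K^d$.

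*Every $K$-definable $N\subset K^d$ of dimension less than $d$ misses some projected ball.* To see this, enlarge $N$ so that it is closed and contains the boundary of the domain of $\phi$. The set $N^*=\overline M\cap\pi^{-1}N$ has dimension less than $d$. Suppose $N$ meets $\pi B(a,b)$. Follow a segment in that ball from a point of $\pi(M\cap B(a,b))$ to its first point in $N$. Lifting the segment to $M$ shows that $N^*$ meets $B(a,Cb)$. By minimality of $d$, this cannot happen for every ball.

Applying this to boundaries of definable sets gives the first of three properties.

**(N1)** The projected balls form a generic family, with no common point in $K^d$.

Let $L$ be its field of germs, with variable $u$. From now on, $\nabla$ and $D$ denote spatial derivatives.

**(N2)** For each $g\in L$ there is $b\in R$ with $|\nabla g|\le|g|/b$.

Indeed, Lemma 2.2(c), applied in each variable, gives $|\nabla g|\operatorname{dist}(\cdot,N)\le C|g|$ with $\dim N<d$.

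We record two complements to (N2).

- On a small projected ball, $g$ is $\sim$ its value at the centre. So every element of $L$ is $\sim$ an element of $K$. In particular, for $a\in K^d$, the element $|u-a|$ is $\asymp$ an element of $R$.
- For a $K$-definable family $g_\lambda$, one $b$ works in (N2) for all small $\lambda\in K^{>0}$. Indeed, the limit set of the exceptional sets $N_\lambda$ as $\lambda\to0$ has dimension less than $d$. So it misses the closure of a projected ball, and then so does $N_\lambda$ for small $\lambda$.

Apply (N2) to $D\phi$ and pass to the frame of a sufficiently small ball. Then $x\prec1$ and $\phi(0)\prec1$. On the unit ball, $\phi$ is jointly C², with $D\phi\preceq1$ and $D^2\phi\prec1$. For $|x|<1/2$, the function $u\mapsto|x-m(u)|^2$ is uniformly convex there and has an interior minimum. This gives a unique decomposition
$$x=m(u)+z,\qquad(Dm)^Tz=0.$$
The maps $u,z$ are $K$-definable and jointly C¹, with bounded derivatives in $x$.

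Write $u(t),z(t)$ for their values on the curve. Since $M$ meets every ball, $z(t)\prec b$ for all $b\in R$. So $u(t)$ eventually lies in every projected ball, and we can identify $g\in L$ with the germ $g(t,u(t))$.

Let $H$ be $K$-definable and jointly C¹ on a ball $B(a,b)$ of the nest, with $H$ and $b\nabla H$ bounded. In the frame $(a,b)$, at every $K$-point $\gamma$ of the unit ball,
$$\partial_tH(\gamma)=H(\gamma)'-\langle\nabla H,\gamma'\rangle$$
is integrable. The supremum principle bounds $|\partial_tH|$ by one integrable germ. By Proposition 3.3, $H$ has finite variation along the curve. This applies to $z/b$ for small $b\in R$. Together with (N2), it also gives:

**(N3)** Every bounded element of $L$ has finite variation along $u(t)$.

The same argument gives an integrable $\delta\in K$ with $|\partial_tm|+|\partial_tDm|\le\delta$.

Call a germ $e$ *small* if $e/b$ is integrable for every $b\in R$. For example, $|z(t)|$ times an integrable germ is small.

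### 5.2 A reduced equation

**Lemma 5.1.** *There is $F\in L^d$ such that $e=\dot u-F$ is small and*
$$DF=Q^{-1}\Lambda Q+(\text{an integrable matrix}),\tag{9}$$
*where $Q,\Lambda$ are matrices over $L$, $\Lambda$ is diagonal, and $Q,Q^{-1}$ are bounded.*

*Proof.* Let $Y$ be the set of $\gamma=m(u)+z\in X(L)$ with $|\gamma|<1/2$ and $z$ normal to $M$ at $m(u)$. Write $\perp$ for normal components, and put $\nu=(\partial_tm)^\perp$ and $P=(Dm)^TV$. For $\psi\in L$, define on $Y$
$$f_\psi=v+\langle\nu,z\rangle+\tfrac12\psi|z|^2,\qquad\omega_\psi=V^\perp-\nu-\psi z.$$
Along the curve, $\omega_\psi=(\dot z-\psi z)^\perp$. Along paths in $Y$, we have $df_\psi=-\langle\omega_\psi,dz\rangle$. Lemma 2.3(a) gives $c_1,\dots,c_N\in L$, depending definably on $\psi$, with
$$\min_i|f_\psi-c_i|\le C|z||\omega_\psi|.$$

*An estimate for $P$.* View $\gamma\in Y$ as a section and differentiate in $u_j$. By (2),
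$$\partial_j[f_\psi(\gamma)]=-P_j-\langle\omega_\psi,\partial_jz\rangle-\langle V-V^\perp,\partial_jz\rangle+\langle\partial_j\nu,z\rangle+\tfrac12|z|^2\partial_j\psi.$$
Differentiating $(Dm)^Tz=0$ shows that the tangential part of $\partial_jz$ has norm at most $C|z|$. Also $|\partial_j\nu|\le C\delta$. Apply (N2) to $z$ and to $f_\psi(\gamma)-c_i$. This gives
$$\min_i|P+\nabla c_i|\le\kappa|z||\omega_\psi|+|z|^2|\nabla\psi|+C|z|(|V|+\delta).\tag{10}$$
Here $C$ is independent of $\gamma$ and $\psi$, and $\kappa=1/b$ for some $b\in R$ that may depend on both.

For fixed $\psi$, we can choose $b$ independently of $\gamma$. If no $\kappa\in L$ worked on all of $Y$, we could choose a definable family $\gamma_\lambda$ violating (10) with $\kappa=1/\lambda$. For small $\lambda\in K^{>0}$, this contradicts the family version of (N2). So there is a least valid $\kappa\ge1$. Unless it equals 1, some $\gamma$ requires at least half of it. Hence it is at most $1/b$ for some $b\in R$.

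*The choice of $\psi$.* The last term of (10) is small along the curve, by Proposition 3.3. We choose $\psi$ so that the other two are small as well.

For $\psi\in K$, we have $\nabla\psi=0$, and $\nabla c_i$ is the partial derivative in $u$ of the $K$-definable function $c_i(u,\psi)$. So, for $\psi\in K$, the least valid $\kappa\ge1$ is the value at $\psi$ of one $L$-definable function $\kappa(\cdot)$. Let $Z\subset L$ be the finite set that Lemma 2.2 assigns to this function. There are two cases.

*Case 1: for some $b_1\in R$, we have $|b^\dagger-b_1^\dagger|\le\frac12\operatorname{dist}(b_1^\dagger,Z)$ for all $b\prec b_1$ in $R$.* By Lemma 2.2(b),
$$\kappa(b^\dagger)\le C\kappa(b_1^\dagger)\le1/b$$
for sufficiently small $b\in R$. Fix such a $b$ and take $\psi=b^\dagger$. The second term of (10) vanishes. The first is at most $|z|\,|\frac d{dt}(z/b)|$, which is small.

*Case 2: otherwise.* For each $b\in R$ there are $b_1\prec b$ in $R$ and $\psi\in Z$ with $|b^\dagger-\psi|\le2|b^\dagger-b_1^\dagger|$. Since $Z$ is finite, one $\psi$ serves for arbitrarily small $b\in R$. Fix it. For those $b$, eventually
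$$|b^\dagger-\psi|\,|z|/b\le2|(b_1/b)'|,$$
and the right side is integrable. Since $z/b$ has finite variation, $\omega_\psi$ is small. Also $\kappa|z|\le1$ eventually, so the first term of (10) is small. Applying (N2) to $\psi-b^\dagger$ gives $|z||\nabla\psi|\le|\psi-b^\dagger|$ eventually. So the second term is small too.

*The equation.* We have shown that $\min_i|P+\nabla c_i|$ is small. Put $G=(Dm)^TDm$. Both $G$ and $G^{-1}$ are bounded. Along the curve,
$$P=(Dm)^T\partial_tm+G\dot u-\big(\tfrac d{dt}Dm\big)^Tz,$$
and the last term is small by (N3). Hence $\min_i|\dot u-F_i|$ is small, where
$$F_i=-G^{-1}\big(\nabla c_i+(Dm)^T\partial_tm\big).\tag{11}$$

For a projected ball with centre $a$ and radius $b$, put $H_b=a'+b^\dagger(u-a)\in L^d$. Then $(\dot u-H_b)/b$ is the derivative of $(u-a)/b$, so it is integrable by (N3). Thus $\min_i|H_b-F_i|/b$ is integrable. This is a minimum of elements of the ordered field $L$, so one index attains it for all late $t$. For that index, $(\dot u-F_i)/b$ is integrable.

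One index serves for arbitrarily small $b\in R$, and hence for all $b\in R$. Let $F=F_i$ for this index.

The germ $F=\dot u-e$ is integrable. Differentiating the identity for $GF$ given by (11) shows that $DF+G^{-1}\nabla^2c_i$ is integrable. Since $L$ is real closed, we can write $-G^{-1/2}(\nabla^2c_i)G^{-1/2}=O^T\Lambda O$, with $O$ orthogonal and $\Lambda$ diagonal. Take $Q=OG^{1/2}$. ∎

The rest of the argument uses only (N1)–(N3) and the conclusion of Lemma 5.1.

### 5.3 Correcting the error

**Lemma 5.2.** *The germ $|D^2F|\,b$ is not integrable for any $b\in R$.*

*Proof.* Suppose $|D^2F|\,b_0$ is integrable. We construct an exact solution of $\dot{\tilde u}=F(t,\tilde u)$ that eventually lies in every projected ball.

Let $\lambda_j$ be the diagonal entries of $\Lambda$. Call $j$ *stable* if $\lambda_j\le b^\dagger$ for all $b\in R$. Shrink $b_0$ so that $\lambda_j>b_0^\dagger$ for all other $j$. By (N2), we may also assume that $|D^2F|$ is comparable to its value at $u(t)$ at all points within distance $\preceq b_0$ of $u(t)$.

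Put $\tilde u=u+Q^{-1}\xi$, and use the maximum norm for $\xi$. The equation becomes
$$\dot\xi=\Lambda\xi+\mathcal E(t,\xi)-Qe,\qquad\mathcal E(t,0)=0.$$
On $|\xi|\le b_0$, the map $\mathcal E$ has an integrable Lipschitz constant $\ell(t)$. This follows from (9), from (N3) applied to $Q$, and from our assumption.

Put $T_j=T$ for stable $j$, and $T_j=\infty$ otherwise. Consider the system
$$\xi_j(t)=\int_{T_j}^t\exp\Big(\int_\tau^t\lambda_j\Big)\big(\mathcal E(\tau,\xi(\tau))-Qe\big)_j\,d\tau.$$
On the range of integration, the exponential is at most $b_0(t)/b_0(\tau)$. Choose $T$ late enough that $\int_T^\infty\ell\le\frac12$ and $\int_T^\infty|Qe|/b_0\le\frac12$. The contraction principle gives a solution with $|\xi|\le b_0$.

Now let $b\prec b_0$ in $R$, and put $w=b+\varepsilon b_0$ for real $\varepsilon>0$. The function $w'/w$ lies between $b^\dagger$ and $b_0^\dagger$. So beyond a time $T'$ independent of $\varepsilon$, the exponentials are at most $w(t)/w(\tau)$. Restart the stable integrals at $T'$. The finite number $S_\varepsilon=\sup_{t\ge T'}|\xi|/w$ satisfies
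$$S_\varepsilon\le\frac{|\xi(T')|}{b(T')}+\int_{T'}^\infty\frac{|Qe|}b+\frac12S_\varepsilon.$$
Letting $\varepsilon\to0$ gives $\xi\preceq b$.

So $\tilde u$ eventually lies in every projected ball, and is therefore decided. By Lemma 2.1(a), $\tilde u\in K^d$. This contradicts (N1). ∎

### 5.4 The remaining case

Choose $k\in K^{>0}$ with $k\asymp|D^2F|$. For $b\in R$, the element $(F-H_b)/b$ is integrable. By Lemma 5.2, it is $\prec kb_1$ for every $b_1\in R$. Applying (N2) to $F-H_b$ gives
$$DF-b^\dagger\,\mathrm{Id}\prec kb\qquad\text{for all }b\in R.\tag{12}$$

Suppose $d\ge2$. The off-diagonal entries of $DF$, and the differences of its diagonal entries, are $\prec kb$ for every $b\in R$. By (N2), their gradients are $\prec k$. Every second derivative of $F$ is a derivative of an off-diagonal entry, except those of the form
$$\partial_i\partial_iF^i=\partial_i(\partial_iF^i-\partial_jF^j)+\partial_j\partial_iF^j\qquad(j\ne i),$$
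where superscripts denote components. Hence $D^2F\prec k$, which is absurd. So $d=1$.

**Reduction to a Riccati equation.** Introduce the new coordinate $\hat u=-(F_u+k^\dagger)/2$. On a small ball, its derivative in $u$ is $\asymp k$. This $K$-definable change of coordinate carries the nest to one with radii $kR$. It preserves (N1)–(N3), and it gives a new reduced equation whose error $\hat u_u\,e$ is small for the new radii. Condition (9) is automatic in dimension one. So Lemma 5.2 and (12) also hold for the new equation.

The old (12) says that $2\hat u+(kb)^\dagger\prec kb$. Rename the new objects $u,R,F$. Then every $b\in R$ is non-integrable, and
$$2u+b^\dagger\prec b,\qquad F_u-b^\dagger\prec|F_{uu}|\,b.\tag{13}$$
For each $c\in K^{>0}$, choose $\beta(c)\in R$ with $2u+c^\dagger\asymp\beta(c)$, using the first complement to (N2). By (13),
$$(c/b)^\dagger\sim2u+c^\dagger\qquad\text{for all }b\prec\beta(c)\text{ in }R.\tag{14}$$

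Put $\Omega=F+u^2$. By (13), $\Omega_u\prec(1+|F_{uu}|)b$ for all $b\in R$. Then (N2) gives $F_{uu}+2\prec1+|F_{uu}|$. So $F_{uu}$ is bounded, and $\Omega_u\prec b$ for all $b\in R$.

We claim that there is $w\in K$ with
$$\Omega-w\prec b^2\qquad\text{for all }b\in R.\tag{15}$$
If $\Omega_u=0$, take $w=\Omega$. Otherwise choose $c\in K^{>0}$ with $c\asymp\Omega_u$. Since $c\prec b$ for all $b\in R$, (14) shows that $2u+c^\dagger<0$. Take a ball of radius $b_0\prec\beta(c)$ on which $\Omega_u\asymp c$, and let $w$ be the value of $\Omega$ at its centre. Then $\Omega-w\preceq cb_0$. For $b\prec\beta(c)$ in $R$, (13) gives
$$(cb_0/b^2)^\dagger\sim2u+c^\dagger.$$
This is negative and non-integrable. Hence $cb_0\prec b^2$, which proves (15).

**A complex solution.** The flow of
$$\dot\zeta=w-\zeta^2$$
acts on the upper half-plane by real Möbius transformations, hence by hyperbolic isometries. Fix a solution $\zeta=\xi+i\eta$ with $\eta>0$. It exists for all late $t$.

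For $b\in R$, the curve $u+ib$ satisfies this equation with defect
$$e+(\Omega-w)-b^2+ib(b^\dagger+2u).$$
By (13) and (15), the hyperbolic norm of the defect is eventually at most $|e|/b+2b$. So the hyperbolic distance from $\zeta$ to $u+ib$ is at most $C+2\int^tb$. Therefore
$$\zeta-u\preceq b\exp\Big(2\int^tb\Big).$$
Given $c\in R$, choose $b\in R$ with $b\prec c$ and $b\prec\beta(c)$. By (14), $(c/b)^\dagger$ is positive and $\succ b$. Hence $\zeta-u\preceq c$. So $\xi$ eventually lies in every ball of the nest, and is decided.

For every $c\in K^{>0}$, the logarithmic derivative of $c/\eta$ is $c^\dagger+2\xi\sim c^\dagger+2u$. It has eventually constant sign and is not integrable. So $\eta/c$ tends to $0$ or to $\infty$. By (N2), every positive $K$-definable function of $\xi$ is $\sim$ such a $c$. Thus $\eta$ is eventually above or eventually below each $K$-definable function of $\xi$. By cell decomposition, the pair $(\xi,\eta)$ is decided.

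This pair solves a polynomial differential equation over $K$. By Lemma 2.1(a), $\xi\in K$. This contradicts (N1).

We conclude that **$x\in K^n$**.

## 6. Proofs of the stated results

**Theorem A.** The field $K$ was chosen independently of the curve. So we have proved the Hardy field statement, and membership of $(t,x(t))$ in $\Sigma$ is eventually constant as $t\to+\infty$.

Let $\vartheta(\tau)$ be $-\tau$ or $T\pm1/\tau$. Where it is defined, $x\circ\vartheta$ is a gradient curve of $\vartheta'(\tau)\,v(\vartheta(\tau),x)$. So membership in $\Sigma$ is constant on a punctured one-sided neighbourhood, within $I$, of every point of the closure of $I$ in $[-\infty,\infty]$. Compactness finishes the proof. ∎

**Corollary B.** Every analytic Riemannian manifold has an analytic isometric embedding in a Euclidean space [GJ]. Restrict the embedding and the function to a relatively compact open subanalytic neighbourhood of the closure of the trajectory. The resulting data are globally subanalytic, and (1) holds with a single stratum. Theorem A gives statement 1.

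The coordinates of $x$ in an analytic chart lie in $K$. Hence so do $|x-x_0|$ and the coordinates of $\dot x/|\dot x|$. These germs are bounded and eventually monotone, and the first is positive with limit zero. This gives statements 2 and 3. ∎

**Corollary C.** For cases 1 and 2, take a Whitney stratification of $\mathcal X$ and work in a chart, with metric matrix $G$. If $w\in\Pi(y)$, then $-\nabla\Phi(y)-G(y)w$ is a regular normal to the cone $T_y\mathcal X$ at $w$. Every normal to that cone is a limiting normal to $\mathcal X$ at $y$ [RW, Proposition 6.27].

By Whitney's condition (a), limiting normals at a point annihilate the tangent space of its stratum. The limiting normal cone has closed graph, and $G,\nabla\Phi$ are continuous. Passing to limits and convex hulls, we find that $\nabla\Phi(x)+G(x)\dot x$ annihilates the tangent space of the current stratum almost everywhere. In case 1, this is (1). In case 2, it becomes (1) after an isometric embedding as above.

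For case 3, take Whitney stratifications of $X$ and of the graph of $v$ that refine C¹ cell decompositions. For all but finitely many $t$, their slices are again Whitney stratifications. Clarke normals to $X_t$ are then orthogonal to its strata. By the projection formula [BDLS], each Clarke subgradient of $v_t$ projects to the gradient of $v_t$ along the stratum. So (1) holds on a common refinement, and Theorem A applies.

For the statement about active sets, apply the finiteness conclusion to the zero set of each constraint. ∎
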